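\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[$C^1$-harmonic capacity of surfaces without tangents]{Continuous Riesz transforms and $C^1$-harmonic capacity\\ of surfaces without tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which surfaces in $\R^n$ carry a measure with continuous Riesz transform.
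We prove that every bounded open set satisfies an isoperimetric inequality in which the perimeter is replaced by the $C^1$-harmonic capacity of the boundary plus the area of the set of points having a normal.
A corresponding inequality holds for topologically thick sets of any dimension and codimension.
As a consequence, such a set has continuous capacity of maximal order in every ball if and only if its tangent points form a null set.
This extends to all dimensions a characterization which, for planar curves, is due to Browder--Wermer, Gamelin--Garnett, and Bishop--Carleson--Garnett--Jones.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

Let $1\leq d<n$ be integers and let $K(z):=z/|z|^{d+1}$ be the $d$-dimensional Riesz kernel in $\R^n$.
This paper is concerned with the capacity
\begin{equation}\label{alpha}
\alpha_d(X):=\sup\{\mu(X)\,:\,\mu\geq0,\ \supp\mu\subset X,\ K*\mu\in C(\R^n,\R^n),\ |K*\mu|\leq1\}
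\end{equation}
of a compact set $X\subset\R^n$.
Here $\mu$ is a finite Borel measure, and the locally integrable function $K*\mu$ is required to have a continuous representative.
If $d=n-1$, then $K*\mu$ is a multiple of the gradient of the Newtonian potential of $\mu$.
Hence
\begin{equation}\label{kappa}
c\,\alpha_{n-1}(X)\leq\kappa_c(X):=\sup\{|\langle\Delta u,1\rangle|\,:\,u\in C^1(\R^n),\ \supp\Delta u\subset X,\ |\nabla u|\leq1\},
\end{equation}
with $c=c(n)>0$.
The quantity $\kappa_c$ is the $C^1$-harmonic capacity.
It governs harmonic approximation in the $C^1$-norm, and its null sets are the removable sets for harmonic functions of class $C^1$, cf.~\cite{Pa90,MP95}.

\subsection*{The critical dimension for \eqref{alpha}}
The capacity $\alpha_d$ is homogeneous of degree $d$.
It vanishes on sets of finite Hausdorff measure $\cH^d$, and in particular on smooth $d$-dimensional surfaces.
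By Frostman's lemma it is positive on sets of Hausdorff dimension larger than $d$.
We ask which $d$-dimensional surfaces $E$ have capacity of the largest possible order in every ball, that is,
\begin{equation}\label{max}
\alpha_d(E\cap\overline B(x,r))\geq c\,r^d\qquad\text{for all $x\in E$ and $0<r\leq r_0$,}
\end{equation}
for some $c>0$.
The answer is given in terms of tangents.

\subsection*{Tangents, normals, and thick sets}
Given a closed set $E$, we write $x\in\Tan(E)$ if $x\in E$ and there is a $d$-dimensional linear subspace $V$ with
\[
\sup\{\dist(y-x,V)\,:\,y\in E\cap B(x,s)\}=o(s)\qquad\text{as $s\to0$.}
\]
Given a Lebesgue measurable set $\Omega$, we write $x\in\partial^*\Omega$ if $\Omega$ has a measure-theoretic normal at $x$.
This means that there is a half-space $H$ with $x\in\partial H$ and $|(\Omega\triangle H)\cap B(x,s)|=o(s^n)$.
We do not assume that $\Omega$ has finite perimeter, so $\partial^*\Omega$ may be empty even for a bounded domain.

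Some topological assumption is needed for \eqref{max}: the four-corner Cantor set has no tangents, but it has finite length.
We call a compact set $X$ \emph{$a$-stable} if there is a $1$-Lipschitz map $g:\R^n\to\R^d$ such that
\begin{equation}\label{stable}
\text{every continuous $\psi:X\to\R^d$ with $\sup\nolimits_X|\psi-g|\leq a$ has a zero.}
\end{equation}
A closed set $E$ is \emph{$d$-thick}, with constants $c_0\in(0,1)$ and $r_0>0$, if for all $x\in E$ and $0<r\leq r_0$ the set $E\cap\overline B(x,r)$ contains a $c_0r$-stable compact set of covering dimension at most $d$.

Every continuum of covering dimension one is $1$-thick.
To see this, take the component of $x$ in $E\cap\overline B(x,r)$ and $g=|\cdot-x|-r/2$.
Further, a topological $d$-cube whose opposite faces $A_i^\pm$ are at distance at least $b$ is $b/(4\sqrt d)$-stable.
This follows from the Poincar\'e--Miranda theorem with $g_i=(\dist(\cdot,A_i^-)-b/2)/\sqrt d$.
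Therefore quasisymmetric images of the $d$-sphere are $d$-thick.
By Reifenberg's disk theorem, so are Reifenberg flat sets with small constant.

\subsection*{Summary of known results}
For a Jordan curve $\Gamma$ in the plane the problem was solved long ago.
Browder and Wermer \cite{BW63} showed that the functions which are continuous on the Riemann sphere and holomorphic off $\Gamma$ form a Dirichlet algebra on $\Gamma$ exactly when the harmonic measures of the two sides are mutually singular.
By a theorem of Gamelin and Garnett \cite{GG71}, this is equivalent to \eqref{max} for continuous analytic capacity.
Bishop, Carleson, Garnett, and Jones \cite{BCGJ89} proved that it is also equivalent to $\cH^1(\Tan(\Gamma))=0$, and Bishop \cite{Bi89} gave a constructive approach.
These arguments depend on conformal mappings and on function algebras.

In higher dimensions, the equivalence between the singularity of the harmonic measures and the absence of tangents was established by Azzam, Mourgoglou, and Tolsa \cite{AMT17}.
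Concerning capacities, Volberg \cite{Vo03} described the Lipschitz harmonic capacity, and Ruiz de Villa and Tolsa \cite{RT10} described $\kappa_c$, in terms of measures with $L_2$-bounded Riesz transform.
Geometric descriptions of such measures are given in \cite{NTV14,DT24}.
To obtain a lower bound from these theorems one still has to produce a suitable measure on the set.
Jones did this for bounded Cauchy transforms on planar continua, see \cite{Paj02}, and D\k{a}browski and Villa \cite{DV25} treated sets with plenty of big projections.
The relations between flatness, tangents, and size of topologically nondegenerate sets are studied in \cite{Da04,AS18,Vi19,Vi20}.
To our knowledge, the capacitary part of the planar theorem has not been extended to surfaces of dimension $d\geq2$.

\subsection*{Main results and strategy of proof}
Our first result holds in codimension one and requires no regularity of the set.
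We write $2Q$ for the concentric double of a cube $Q$.

\begin{thm}\label{MT1}
There is a constant $C=C(n)$ such that
\begin{equation}\label{relative}
\min\{|Q\cap\Omega|,|Q\setminus\Omega|\}^{\frac{n-1}{n}}\leq C\big(\alpha_{n-1}(\partial\Omega\cap\overline{2Q})+\cH^{n-1}(\partial^*\Omega\cap2Q)\big)
\end{equation}
for every measurable set $\Omega\subset\R^n$ and every open cube $Q$.
In particular, if $\Omega$ is bounded, then
\begin{equation}\label{iso}
|\Omega|^{\frac{n-1}{n}}\leq C\big(\kappa_c(\partial\Omega)+\cH^{n-1}(\partial^*\Omega)\big).
\end{equation}
\end{thm}

Thus, if the boundary of a bounded domain has a normal almost nowhere, then it is not removable for $C^1$ harmonic functions.
The second result covers all dimensions and codimensions.

\begin{thm}\label{MT2}
Let $E\subset\R^n$ be $d$-thick with constants $c_0$ and $r_0$.
\begin{itemize}
\item[(i)] {\em (Lower bound)} There is a constant $C=C(n,c_0)$ such that
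\[
r^d\leq C\big(\alpha_d(E\cap\overline B(x,r))+\cH^d(\Tan(E)\cap B(x,r))\big),\qquad x\in E,\ 0<r\leq r_0.
\]
\item[(ii)] {\em (Characterization)} Property \eqref{max} holds if and only if $\cH^d(\Tan(E))=0$.
For $d=n-1$ the same is true with $\kappa_c$ in place of $\alpha_d$.
\end{itemize}
\end{thm}

Together with \cite{AMT17}, Theorem~\ref{MT1} also gives the link with harmonic measure.
An open set satisfies the corkscrew condition if there are $c,r_0>0$ such that each ball of radius $r\leq r_0$ centered on its boundary contains a ball of radius $cr$ lying in the set.

\begin{thm}\label{MT3}
Let $n\geq3$ and let $\Omega^+\subset\R^n$ be a bounded domain.
Assume that $\Omega^-:=\R^n\setminus\overline{\Omega^+}$ is a domain with the same boundary $E$, and that both domains satisfy the corkscrew condition.
Then, with $d=n-1$, the following are equivalent:
\begin{itemize}
\item[(i)] The harmonic measures of $\Omega^+$ and $\Omega^-$ are mutually singular;
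\item[(ii)] $\cH^{n-1}(\Tan(E))=0$;
\item[(iii)] There is $c>0$ with $\kappa_c(E\cap\overline B(x,r))\geq c\,r^{n-1}$ for all $x\in E$ and $0<r\leq r_0$.
\end{itemize}
\end{thm}

\begin{rem}
The absence of tangents is a qualitative assumption, and it does not force the Hausdorff dimension to exceed $d$.
Nevertheless, the constant which Theorem~\ref{MT2} gives in \eqref{max} depends only on $n$ and $c_0$.
At the other extreme, a $d$-thick set whose compact subsets have zero capacity has tangents on a set of measure at least $r^d/C$ in each ball $B(x,r)$ as above.
\end{rem}

The measure in \eqref{alpha} is constructed by repeatedly distributing the mass of a ball among finitely many smaller balls.
Each step halves the density and changes the Riesz transform by at most a multiple of the current density.
The transforms therefore converge uniformly.
Such a step is produced by the Hahn--Banach theorem, in the spirit of the dualization of weak type estimates in \cite{DO82}.
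It suffices to find, for each given finite measure, one small ball on the surface where this measure has low density and a controlled Riesz transform.

Suppose that there is no such ball.
Then the surface can be modified, only where the Riesz transform of the given measure is large, into a surface of bounded area.
By ideas of David and Semmes \cite{DS00} and of Jones, Katz, and Vargas \cite{JKV97}, the new surface has a large piece in a uniformly rectifiable set.
The weak type estimate shows that much of this piece was not modified, and a blow-up argument then yields tangents of the original surface.

\subsection*{Organization of the paper}
Section~\ref{Sec:2} contains the estimates for a maximal function and an upper bound for the capacities near tangent points.
In Section~\ref{Sec:3} we find the balls of low density.
The measure is constructed in Section~\ref{Sec:4}, which ends with the proofs of the three theorems.
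Two geometric lemmas needed in Section~\ref{Sec:3} are proved in Appendix~\ref{Sec:A}.

\section{Preliminaries}\label{Sec:2}
After fixing the notation, we introduce a maximal function and study it near rectifiable sets.
We then show that tangents are an obstruction to \eqref{max}.

\subsection*{Notation}
Balls $B(x,r)$ are open, and $tB(x,r):=B(x,tr)$.
We write $|A|$ for the Lebesgue measure of $A$ and normalize $\cH^d$ to be Lebesgue measure on $d$-planes.
Unless stated otherwise, the positive constants $c$ and $C$ depend only on $n$.
We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$, and a continuous function $\varphi$ with ${\bf 1}_{B(0,3n)}\leq\varphi\leq{\bf 1}_{B(0,4n)}$.
For $r>0$ we set
\[
K_r(z):=\chi(|z|/r)K(z),\qquad P_r(z):=\frac{r}{(r+|z|)^{d+1}}.
\]
Then $|K_r|\leq Cr^{-d}$ and $r|\nabla K_r|\leq CP_r$.
Consequently,
\begin{equation}\label{shift}
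|K_r(z-x)-K_r(z-y)|+P_r(z-x)\leq CP_r(z-y)\qquad\text{if $|x-y|\leq100nr$.}
\end{equation}

A closed set $\Sigma$ with more than one point is called \emph{$M$-regular} if, for all $x\in\Sigma$ and $0<r<\diam\Sigma$, there is a graph $\Gamma$ of an $M$-Lipschitz map over some $d$-plane such that
\begin{equation}\label{regular}
M^{-1}r^d\leq\cH^d(\Sigma\cap\Gamma\cap B(x,r))\leq\cH^d(\Sigma\cap B(x,r))\leq Mr^d.
\end{equation}
In other words, $\Sigma$ is Ahlfors regular and has big pieces of Lipschitz graphs.
Such sets are countably $d$-rectifiable.

\subsection*{A maximal function}
A \emph{test pair} $(\sigma,\nu)$ consists of a positive Borel measure $\sigma$ with $\sigma(\R^n)\leq2$ and an $\R^n$-valued measure $\nu$ with $|\nu|\leq\sigma$.
We associate to it the functions
\[
N_r(x):=\Big|\int K_r(z-x)\cdot d\nu(z)\Big|+\int P_r(z-x)\,d\sigma(z),\qquad N(x):=\sup_{r>0}N_r(x).
\]
Each $N_r$ is continuous, so the sublevel sets of $N$ are closed.

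\begin{lemma}\label{L:max}
Let $(\sigma,\nu)$ be a test pair and $\lambda>0$.
Set $G:=\{N\leq\lambda\}$ and $\delta:=\dist(\cdot,G)$.
\begin{itemize}
\item[(i)] We have $|\R^n\setminus G|\leq C\lambda^{-n/d}$ and $\delta\leq C\lambda^{-1/d}$.
\item[(ii)] There is $C_0=C_0(n)\geq1$ such that $N_r(x)\leq C_0\lambda$ whenever $\delta(x)\leq100nr$.
\item[(iii)] If $\Sigma$ is $M$-regular, then $\cH^d(\Sigma\setminus G)\leq C(n,M)/\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $N(x)\leq C\int|z-x|^{-d}d\sigma(z)$, and the right side has bounded norm in weak $L_{n/d}(\R^n)$.
This gives the first bound in (i), which implies the second.
Claim (ii) follows from \eqref{shift}.

For (iii) we use two standard facts.
The Riesz transform is bounded in $L_2(\cH^d|_\Sigma)$, with a bound depending only on $n$ and $M$, cf.~\cite[Part III]{Da91}.
Therefore the maximal Riesz transform maps finite measures on $\R^n$ boundedly into weak $L_1(\cH^d|_\Sigma)$, cf.~\cite[Chapter 2]{To14}.
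Since $K_r$ is an average of sharp truncations of $K$, this controls the first term of $N_r$.
The second term is at most $C\sup_{s>0}s^{-d}\sigma(B(x,s))$, which satisfies the same weak type estimate by Vitali's covering lemma.
\end{proof}

\begin{lemma}\label{L:blow}
There is $C_1=C_1(n)\geq1$ with the following property.
Let $(\sigma,\nu)$ be a test pair and let $\Sigma$ be $M$-regular for some $M$.
Then, for $\cH^d$-almost every $x\in\Sigma$:
\begin{itemize}
\item[(i)] There is a $d$-dimensional subspace $V$ such that, for each $\varepsilon>0$,
\[
\sigma(\{z\in B(x,s)\,:\,\dist(z-x,V)\geq\varepsilon s\})=o(s^d)\qquad\text{as $s\to0$;}
\]
\item[(ii)] If $\lambda>C_1N(x)$, then the set $\{N\leq\lambda\}$ has Lebesgue density one at $x$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $\sigma^s(A):=s^{-d}\sigma(x+sA)$ and define $\nu^s$ in the same way.
We differentiate $\sigma$ and $\nu$ with respect to $\cH^d|_\Sigma$ and use the rectifiability of $\Sigma$.
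For almost every $x\in\Sigma$ this gives a subspace $V$, a number $a\geq0$, and a vector $b$ with $|b|\leq a$ such that
\[
\sigma^s\to a\,\cH^d|_V\quad\text{and}\quad\nu^s\to b\,\cH^d|_V\qquad\text{vaguely as $s\to0$.}
\]
This implies (i).
Moreover, $a\leq CN(x)$, because $\sigma(B(x,s))\leq Cs^dN_s(x)$.

The functions associated to $(\sigma^s,\nu^s)$ are $N^s_r(y)=N_{sr}(x+sy)$.
Fix $\varepsilon\in(0,1)$ and let $|y|\leq1$.
For $r\geq1$, \eqref{shift} yields $N_r^s(y)\leq CN(x)$.
For $\varepsilon\leq r\leq1$ we have $P_r\leq\varphi P_r+CP_1$, and thus
\[
N_r^s(y)\leq CN_1^s(y)+\Big|\int(K_r-K_1)(z-y)\cdot d\nu^s(z)\Big|+\int(\varphi P_r)(z-y)\,d\sigma^s(z).
\]
The integrands are bounded, equicontinuous, and supported in a fixed ball.
Hence both integrals converge as $s\to0$, uniformly in $y$ and $r$.
We claim that their limits are bounded by $Ca$.
Indeed, $\int_VP_r(z-y)\,d\cH^d(z)\leq C$.
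The component of $\int_V(K_r-K_1)(z-y)\,d\cH^d(z)$ in $V$ vanishes by symmetry, and the normal component is at most $\dist(y,V)\int_V|z-y|^{-d-1}d\cH^d(z)\leq C$ (it is zero if $y\in V$).
Thus
\begin{equation}\label{B1}
\limsup_{s\to0}\ \sup\{N^s_r(y)\,:\,|y|\leq1,\ r\geq\varepsilon\}\leq CN(x),
\end{equation}
with $C$ independent of $\varepsilon$.
Finally, for $r\leq\varepsilon$,
\begin{equation}\label{B2}
N_r^s(y)\leq CN_\varepsilon^s(y)+C\int_{B(y,\varepsilon)}|z-y|^{-d}\,d\sigma^s(z).
\end{equation}
By Fubini's theorem and (i), the last term tends to zero in $L_1$ on the set of $y\in B(0,1)$ with $\dist(y,V)\geq2\varepsilon$.
If $C_1$ is large enough and $\lambda>C_1N(x)$, then \eqref{B1} and \eqref{B2} give
\[
\limsup_{s\to0}|\{y\in B(0,1)\,:\,N(x+sy)>\lambda\}|\leq C\varepsilon.
\]
Letting $\varepsilon\to0$, we obtain (ii).
\end{proof}

\subsection*{The capacity near tangent points}

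\begin{lemma}\label{L:upper}
Let $E$ be closed and $\cH^d(\Tan(E))>0$.
Then there is $x\in E$ such that $\alpha_d(E\cap\overline B(x,r))=o(r^d)$ as $r\to0$.
If $d=n-1$, the same holds for $\kappa_c$.
\end{lemma}
\begin{proof}
\noindent{\em Step 1.}
Let $V$ be a $d$-dimensional subspace with orthogonal projection $\pi$, and let $D$ be a ball.
The set
\[
F:=\{z\in E\cap\overline D\,:\,|y-z|\leq2|\pi(y-z)|\text{ for all $y\in E\cap2D$}\}
\]
is compact, and countably many such sets cover $\Tan(E)$.
We fix one with $\cH^d(F)>0$.
As $\pi|_F$ is bi-Lipschitz, we have $\cH^d(F)<\infty$, and there is $x\in F$ such that $\pi x$ is a density point of $\pi F$.

Let $r$ be so small that $X:=E\cap\overline B(x,r)\subset2D$.
Then $\pi(X\setminus F)$ is disjoint from $\pi F$.
The Whitney cubes $W$ of $V\setminus\pi F$ which meet $\pi X$ lie in $B(\pi x,Cr)$, so their total measure is $o(r^d)$.
By the definition of $F$ we also have $\diam(X\cap\pi^{-1}W)\leq C\diam W$.
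Hence $X\setminus F$ is covered by balls with radii $r_j$ such that $\sum r_j^d=o(r^d)$.
For each $h>0$, the set $F$ is covered by balls with radii $r_j'\leq h$ such that $\sum(r_j')^d\leq C\cH^d(F)$.

We pass to a finite subcover of $X$, cover each ball by at most $C$ closed dyadic cubes of comparable size, and keep only the maximal cubes.
This gives non-overlapping cubes $R$, with side lengths $\ell(R)$, whose union contains $X$ in its interior.
For each continuous vector field $\Phi$ with $|\Phi|\leq1$ they satisfy
\begin{equation}\label{osc}
\limsup_{h\to0}\sum_R\ell(R)^d\osc(\Phi,CR)\leq C\sum_jr_j^d=o(r^d).
\end{equation}

\noindent{\em Step 2.}
Let $\mu$ be as in \eqref{alpha} and $\Phi:=K*\mu$.
If $d<n-1$, then $\dv K=(n-d-1)|z|^{-d-1}$, while for $d=n-1$ the distribution $\dv K$ is a positive point mass.
Testing $\dv\Phi$ with a cutoff function which equals $1$ on $B(y,2s)$, we find
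\[
s^{n-d-1}\mu(B(y,s))\leq Cs^{n-1}\osc(\Phi,B(y,3s)).
\]
Together with \eqref{osc}, this proves the claim for $\alpha_d$.
If $u$ is as in \eqref{kappa}, then $\langle\Delta u,1\rangle$ is the flux of $\nabla u$ through the boundary of $\bigcup R$.
This is the sum of the fluxes through the boundaries $\partial R$, each of which is at most $C\ell(R)^{n-1}\osc(\nabla u,R)$ in modulus.
We conclude again by \eqref{osc}.
\end{proof}

\section{On the existence of balls of low density}\label{Sec:3}
Given a test pair and $\Lambda\geq1$, we call a ball $B(x,r)$ \emph{$\Lambda$-light} if
\begin{equation}\label{light}
r\leq1/2,\qquad\sigma(B(x,4nr))\leq r^d/8,\qquad\text{and}\qquad N_r(x)\leq\Lambda.
\end{equation}
In this section we show that light balls can be found on any surface with few tangents.
We use two geometric lemmas, whose proofs are given in Appendix~\ref{Sec:A}.
From now on $v:=|B(0,1)|/2$.

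\begin{lemma}\label{L:BV}
Let $d=n-1$ and $L>0$.
There is $M=M(n,L)$ with the following property.
If $Q$ is an open cube, $F\subset Q$ has perimeter at most $L$ in $Q$, and $\min\{|F|,|Q\setminus F|\}\geq v/2$, then there is an $M$-regular set $\Sigma$ with $\cH^d(\Sigma\cap\partial^*F\cap Q)\geq1/M$.
\end{lemma}

\begin{lemma}\label{L:top}
Let $L>0$ and $a\in(0,1)$.
There is $M=M(n,L,a)$ with the following property.
If $Y\subset\overline B(0,2)$ is compact and $3a$-stable, and $\cH^d(Y)\leq L$, then there is an $M$-regular set $\Sigma$ with $\cH^d(\Sigma\cap Y)\geq1/M$.
\end{lemma}

We begin with codimension one.
A ball $B$ is \emph{balanced} for $\Omega$ if $|B\cap\Omega|=|B|/2$.

\begin{prop}\label{P:1}
Let $d=n-1$.
There are constants $\Lambda\geq1$ and $\varepsilon_0>0$, depending only on $n$, with the following property.
Let $\Omega$ be measurable and let $Q$ be an open cube such that
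\[
\min\{|Q\cap\Omega|,|Q\setminus\Omega|\}\geq v\qquad\text{and}\qquad\cH^d(\partial^*\Omega\cap Q)\leq\varepsilon_0.
\]
Then, for every test pair, there is a balanced $\Lambda$-light ball with center in $\overline Q$.
\end{prop}
\begin{proof}
Let $\lambda=\lambda(n)\geq1$ be large, and let $G$ and $\delta$ be as in Lemma~\ref{L:max}.
We may assume that $\delta\leq1$ and $|\R^n\setminus G|\leq v/2$.
Set $\Lambda:=C_0\lambda$ and suppose that the required ball does not exist.
By Lemma~\ref{L:max}~(ii), every balanced ball $B(x,r)$ with $x\in\overline Q$ then satisfies
\begin{equation}\label{F1}
\sigma(B(x,4nr))>r^d/8\qquad\text{provided that}\quad\frac{\delta(x)}{100n}\leq r\leq\frac12.
\end{equation}

\noindent{\em Step 1: A set of finite perimeter.}
For $0<h<1/2$ we define the continuous functions
\[
\rho_h(x):=\max\Big\{h,\frac{\delta(x)}{100n}\Big\},\qquad a_h(x):=\frac{|\Omega\cap B(x,\rho_h(x))|}{|B(x,\rho_h(x))|}.
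\]
The set $Z_h:=\overline Q\cap\{a_h=1/2\}$ is compact.
By Vitali's lemma there are finitely many $x_j\in Z_h$ such that, with $\rho_j:=\rho_h(x_j)$, the balls $B(x_j,4n\rho_j)$ are disjoint and the balls $B_j:=B(x_j,12n\rho_j)$ cover $Z_h$.
From \eqref{F1} we get $\sum\rho_j^d\leq16$.
Let
\[
F_h:=Q\cap\Big(\{a_h>1/2\}\cup\bigcup_jB_j\Big).
\]
Then $Q\cap\partial F_h\subset\bigcup\partial B_j$.
Thus the perimeter of $F_h$ in $Q$ is bounded by a constant $L=L(n)$, which is independent of $h$, $Q$, and $\lambda$.
Along a sequence $h\to0$, the sets $F_h$ converge in $L_1(Q)$ to a set $F\subset Q$ of perimeter at most $L$ in $Q$.

The balls $B_j$ with $\rho_j>h$ do not meet $G$.
Those with $\rho_j=h$ have total volume at most $Ch$.
On $G$ we have $\rho_h=h$, so that $a_h\to{\bf 1}_\Omega$ almost everywhere on $G$.
It follows that
\begin{equation}\label{agree}
{\bf 1}_F={\bf 1}_\Omega\qquad\text{almost everywhere on $Q\cap G$.}
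\end{equation}
In particular, $\min\{|F|,|Q\setminus F|\}\geq v/2$.\medskip

\noindent{\em Step 2: Normals of $\Omega$.}
Let $M=M(n)$ and $\Sigma$ be given by Lemma~\ref{L:BV}.
As $M$ does not depend on $\lambda$, Lemma~\ref{L:max}~(iii) allows us to choose $\lambda$ such that
\begin{equation}\label{choice}
\cH^d(\Sigma\cap\{C_1N\geq\lambda\})\leq\frac1{2M}.
\end{equation}
Then the set $\Sigma\cap\partial^*F\cap Q\cap\{C_1N<\lambda\}$ has measure at least $1/(2M)$.
By Lemma~\ref{L:blow}~(ii), $G$ has density one at almost every point $x$ of this set.
In view of \eqref{agree}, the normal of $F$ at such a point is also a normal of $\Omega$.
Hence $\cH^d(\partial^*\Omega\cap Q)\geq1/(2M)$, which is a contradiction for $\varepsilon_0:=1/(4M)$.
\end{proof}

In arbitrary codimension, the set of finite perimeter is replaced by a continuous image of the surface.

\begin{prop}\label{P:2}
Given $c_0\in(0,1)$, there are constants $\Lambda\geq1$ and $\varepsilon_0>0$, depending only on $n$ and $c_0$, with the following property.
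Let $E$ be closed, with $\cH^d(\Tan(E)\cap\overline B(0,1))\leq\varepsilon_0$.
Assume that $E\cap\overline B(0,1)$ contains a $c_0$-stable compact set $X$ of covering dimension at most $d$.
Then, for every test pair, there is a $\Lambda$-light ball with center in $E\cap\overline B(0,2)$.
\end{prop}
\begin{proof}
Let $\lambda=\lambda(n,c_0)\geq1$ be large, and let $G$ and $\delta$ be as in Lemma~\ref{L:max}.
We may assume that $\delta\leq c_0$.
Set $\Lambda:=C_0\lambda$ and suppose that the required ball does not exist.
As before, for $r>0$,
\begin{equation}\label{F2}
\sigma(B(x,4nr))>r^d/8\qquad\text{if $x\in E\cap\overline B(0,2)$ and}\quad\frac{\delta(x)}{100n}\leq r\leq\frac12.
\end{equation}

\noindent{\em Step 1: A stable set of bounded measure.}
At points of $X\cap G$ the estimate \eqref{F2} holds for all small $r$.
Vitali's lemma therefore gives $\cH^d(X\cap G)\leq C$.

Next, choose points $x_j\in X':=X\setminus G$ such that, with $\delta_j:=\delta(x_j)$, the balls $B(x_j,\delta_j/25)$ are disjoint and the balls $B_j:=B(x_j,\delta_j/5)$ cover $X'$.
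Using \eqref{F2} with $r=\delta_j/(100n)$, we obtain $\sum\delta_j^d\leq C$.
On $B_j$ we have $4\delta_j/5\leq\delta\leq6\delta_j/5$.
Thus intersecting balls have comparable radii, and each $B_j$ meets at most $C$ of the others.

The metric space $X'$ has covering dimension at most $d$.
By Dowker's theorem, cf.~\cite[Section 7.2]{En89}, its locally finite open cover $\{B_j\cap X'\}$ has an open shrinking in which each point lies in at most $d+1$ sets.
Let $\{\phi_j\}$ be a partition of unity subordinate to this shrinking, and define
\[
f(x):=\sum_j\phi_j(x)x_j\quad\text{for $x\in X'$},\qquad f(x):=x\quad\text{for $x\in X\cap G$.}
\]
Then $|f(x)-x|\leq\delta(x)/4$.
Hence $f$ is continuous on $X$, and the compact set $Y:=f(X)\subset\overline B(0,2)$ satisfies
\begin{equation}\label{agree2}
Y\cap G=X\cap G.
\end{equation}
The set $f(X')$ lies in a union of simplices of dimension at most $d$, each spanned by points $x_j$ whose balls $B_j$ have a common point.
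Therefore
\[
\cH^d(Y)\leq\cH^d(X\cap G)+C\sum_j\delta_j^d\leq L=L(n).
\]
Moreover, $Y$ is $(c_0/2)$-stable.
Indeed, let $g$ be the map associated to $X$ by \eqref{stable}.
If $|\psi-g|\leq c_0/2$ on $Y$, then $|\psi\circ f-g|\leq c_0$ on $X$, so that $\psi$ has a zero.\medskip

\noindent{\em Step 2: Tangents of $E$.}
Let $M=M(n,c_0)$ and $\Sigma$ be given by Lemma~\ref{L:top}, and choose $\lambda$ such that \eqref{choice} holds.
The set $H:=\Sigma\cap Y\cap\{C_1N<\lambda\}$ has measure at least $1/(2M)$, and $H\subset X$ by \eqref{agree2}.
Let $x\in H$ satisfy the conclusions of Lemma~\ref{L:blow}, with subspace $V$.
We claim that $x\in\Tan(E)$.

Otherwise there are $\varepsilon\in(0,1)$, arbitrarily small $s>0$, and points $y\in E\cap B(x,s)$ with $\dist(y-x,V)\geq\varepsilon s$.
Let $r:=\varepsilon s/(8n)$.
Since $G$ has density one at $x$, the ball $B(y,r)$ meets $G$ when $s$ is small.
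Then \eqref{F2} gives
\[
\sigma(B(y,\varepsilon s/2))>\frac18\Big(\frac{\varepsilon s}{8n}\Big)^d.
\]
This ball lies in $B(x,2s)$ and has distance at least $\varepsilon s/2$ from $x+V$, contrary to Lemma~\ref{L:blow}~(i).
This proves the claim.
Thus $\cH^d(\Tan(E)\cap\overline B(0,1))\geq1/(2M)$, which is a contradiction for $\varepsilon_0:=1/(4M)$.
\end{proof}

\section{The construction of the measure}\label{Sec:4}
We treat the following two situations together:
\begin{itemize}
\item[(a)] $d=n-1$, $\Omega$ is measurable, $E:=\partial\Omega$, and $\cT:=\partial^*\Omega$.
A ball is \emph{admissible} if it is balanced for $\Omega$.
\item[(b)] $E$ is $d$-thick and $\cT:=\Tan(E)$.
A ball is \emph{admissible} if its center lies in $E$ and its radius is at most $r_0$.
\end{itemize}
In both cases $E$ is closed and every admissible ball meets $E$.
Let $\Lambda$ and $\varepsilon_0$ be the constants from Proposition~\ref{P:1} in case (a) and from Proposition~\ref{P:2} in case (b).
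We denote by $\cB$ the family of admissible balls $B=B(x,r)$ with
\[
\cH^d(\cT\cap3nB)\leq\varepsilon_0r^d.
\]

Let $Z\subset\R^n$ and $\rho>0$.
A \emph{splitting of $Z$ at scale $\rho$} is a finite family of balls $B_i=B(x_i,r_i)\in\cB$, with $x_i\in Z$ and $r_i\leq\rho/2$, together with weights $m_i>0$ of sum one, such that for all $z\in\R^n$
\begin{align}
\sum_im_ir_i^{-d}{\bf 1}_{3nB_i}(z)&\leq\frac12\rho^{-d},\label{S1}\\
\Big|\sum_im_iK_{r_i}(z-x_i)\Big|+\sum_im_iP_{r_i}(z-x_i)&\leq6\Lambda\rho^{-d}.\label{S2}
\end{align}

\begin{lemma}\label{L:split}\leavevmode
\begin{itemize}
\item[(i)] If $B(x,\rho)\in\cB$, then $\overline B(x,n\rho)$ has a splitting at scale $\rho$.
\item[(ii)] In case {\rm(a)}, let $Q$ be an open cube of side length at least $6n\rho$ such that
\[
\min\{|Q\cap\Omega|,|Q\setminus\Omega|\}\geq v\rho^n\qquad\text{and}\qquad\cH^d(\cT\cap2Q)\leq\varepsilon_0\rho^d.
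\]
Then $\overline Q$ has a splitting at scale $\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
By scaling and translation we may assume that $\rho=1$ and, in (i), that $x=0$.
We set $Z:=\overline B(0,n)$ and $O:=B(0,3n)$ in (i), and $Z:=\overline Q$ and $O:=2Q$ in (ii).
Then $\cH^d(\cT\cap O)\leq\varepsilon_0$, and $B(y,3nr)\subset O$ for $y\in Z$ and $r\leq1/2$.
For every test pair there is an admissible $\Lambda$-light ball with center in $Z$.
This follows from Proposition~\ref{P:2} in case (b), and from Proposition~\ref{P:1} in case (a), where for (i) we use the cube $(-1,1)^n$.

Let $C_0(\R^n,\R^{n+2})$ be the space of continuous maps vanishing at infinity, with the supremum norm.
Let $\mathcal C$ be the convex hull of the maps
\[
\Phi_{y,r}:=\Big(8r^{-d}\varphi\Big(\frac{\cdot-y}{r}\Big),\ \Lambda^{-1}P_r(\cdot-y),\ \Lambda^{-1}K_r(\cdot-y)\Big),
\]
where $B(y,r)\in\cB$, $y\in Z$, and $r\leq1/2$.
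A functional of norm one on this space is a vector measure $\tau=(\tau_1,\tau_2,\nu)$ of total variation one.
We define the Borel measure
\[
\sigma(A):=|\tau|(A)+\varepsilon_0^{-1}\cH^d(A\cap\cT\cap O).
\]
Then $(\sigma,\nu)$ is a test pair.
Let $B(y,r)$ be an admissible $\Lambda$-light ball for it, with $y\in Z$.
By \eqref{light} we have $\cH^d(\cT\cap B(y,3nr))\leq\varepsilon_0r^d/8$, so that $B(y,r)\in\cB$.
In particular, $\mathcal C$ is not empty.
Furthermore,
\[
\int\Phi_{y,r}\cdot d\tau\leq8r^{-d}\sigma(B(y,4nr))+\Lambda^{-1}N_r(y)\leq2.
\]
Thus no functional separates $\mathcal C$ from the open ball of radius $3$ about the origin.
By the Hahn--Banach theorem, $\mathcal C$ contains an element of norm less than $3$.
The balls and weights defining this element satisfy \eqref{S1} and \eqref{S2}.
\end{proof}

\begin{prop}\label{P:3}
Assume that the compact set $Z$ has a splitting at scale $\rho$.
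Then there is a probability measure $\mu$, supported in $E\cap\{\dist(\cdot,Z)\leq n\rho\}$, such that $K*\mu$ is continuous and $|K*\mu|\leq C\Lambda\rho^{-d}$.
\end{prop}
\begin{proof}
For each ball in $\cB$ we fix a splitting as in Lemma~\ref{L:split}~(i).
We define a Markov chain of balls $B_k=B(x_k,r_k)\in\cB$, $k\geq1$, using the weights as probabilities.
The ball $B_1$ is drawn from the splitting of $Z$, and $B_{k+1}$ is drawn from the splitting associated to $B_k$.
Each $B_k$ takes finitely many values, and
\[
r_1\leq\rho/2,\qquad r_{k+1}\leq r_k/2,\qquad|x_{k+1}-x_k|\leq nr_k,\qquad3nB_{k+1}\subset3nB_k.
\]
Hence $x_k$ converges to a random point $\xi\in E$ with $|\xi-x_k|\leq2nr_k$.
Let $\mu$ be the law of $\xi$.
It has the stated support.
Since the balls $3nB_k$ are nested, \eqref{S1} yields by induction
\begin{equation}\label{decay}
\E\big[r_k^{-d}{\bf 1}_{3nB_k}(z)\big]\leq2^{-k}\rho^{-d},\qquad z\in\R^n.
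\end{equation}

Consider the continuous functions $U_k(z):=\E[K_{r_k}(z-\xi)]$.
According to \eqref{shift},
\begin{equation}\label{move}
|K_{r_k}(z-\xi)-K_{r_k}(z-x_k)|\leq CP_{r_k}(z-x_k).
\end{equation}
Together with \eqref{S2}, this shows that $|U_1|\leq C\Lambda\rho^{-d}$.
Next, $U_{k+1}-U_k=\E[W_k]$, where
\[
W_k(z):=\E\big[(K_{r_{k+1}}-K_{r_k})(z-\xi)\,\big|\,B_k\big].
\]
The kernel $K_{r_{k+1}}-K_{r_k}$ vanishes outside $B(0,r_k)$, so $W_k$ vanishes outside $3nB_k$.
We apply \eqref{move} with index $k+1$, then \eqref{S2} for the splitting associated to $B_k$, and finally the bound $|K_{r_k}|\leq Cr_k^{-d}$.
This gives
\[
|W_k|\leq C\Lambda r_k^{-d}{\bf 1}_{3nB_k}.
\]
By \eqref{decay} it follows that $|U_{k+1}-U_k|\leq C\Lambda2^{-k}\rho^{-d}$.
Thus $U_k$ converges uniformly to a continuous function bounded by $C\Lambda\rho^{-d}$.
This function is $K*\mu$, because
\[
\|U_k-K*\mu\|_{L_1(\R^n)}\leq\E\int_{B(0,r_k)}|z|^{-d}\,dz\leq C(2^{-k}\rho)^{n-d}\to0.\qedhere
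\]
\end{proof}

It remains to deduce the main results.

\begin{proof}[Proof of Theorem~\ref{MT1}]
Let $m:=\min\{|Q\cap\Omega|,|Q\setminus\Omega|\}$, which we may assume to be positive.
Set $\rho:=c\,m^{1/n}$, where $c=c(n)$ is so small that $v\rho^n\leq m$ and $6n\rho\leq m^{1/n}$.
The side length of $Q$ is then at least $6n\rho$.
If $\cH^{n-1}(\partial^*\Omega\cap2Q)>\varepsilon_0\rho^{n-1}$, then \eqref{relative} is clear.
Otherwise, Lemma~\ref{L:split}~(ii) and Proposition~\ref{P:3} give $\alpha_{n-1}(\partial\Omega\cap\overline{2Q})\geq\rho^{n-1}/(C\Lambda)$, and \eqref{relative} follows again.
For bounded $\Omega$ we take a large cube and use \eqref{kappa} to obtain \eqref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
{\em Lower bound:}
Let $\rho:=r/(3n)$.
We may assume that $\cH^d(\Tan(E)\cap B(x,r))\leq\varepsilon_0\rho^d$, which means that $B(x,\rho)\in\cB$.
Lemma~\ref{L:split}~(i) and Proposition~\ref{P:3} then give $\alpha_d(E\cap\overline B(x,r))\geq\rho^d/(C\Lambda)$.\medskip

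\noindent{\em Characterization:}
If $\cH^d(\Tan(E))=0$, then (i) gives \eqref{max}, and for $d=n-1$ the version for $\kappa_c$ follows from \eqref{kappa}.
If $\cH^d(\Tan(E))>0$, then both versions fail by Lemma~\ref{L:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT3}]
The main theorem of \cite{AMT17} states that (i) and (ii) are equivalent for complementary domains with a common boundary which satisfy the capacity density condition.
This condition is implied by the corkscrew conditions.
By Lemma~\ref{L:upper}, (iii) implies (ii).

Assume (ii).
Every ball of radius $s\leq r_0$ centered on $E$ meets each of $\Omega^\pm$ in a set of volume at least $cs^n$, where $c$ now depends on the corkscrew constants.
Hence, if $\Omega^+$ is asymptotic in measure to a half-space $H$ at $x$, then all points of $E\cap B(x,s)$ lie within distance $o(s)$ of $\partial H$.
This shows that $\partial^*\Omega^+\subset\Tan(E)$.
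Now (iii) follows from \eqref{relative} and \eqref{kappa}, applied to the cube of side length $r/(2\sqrt n)$ centered at $x$.
\end{proof}

\appendix
\section{Geometric results used in Section~\ref{Sec:3}}\label{Sec:A}
Lemma~\ref{L:BV} is a version, for sets of finite perimeter, of a result of Jones, Katz, and Vargas \cite{JKV97}.
We give a direct proof by slicing.

\begin{proof}[Proof of Lemma~\ref{L:BV}]
In this proof the constants may also depend on $L$.\medskip

\noindent{\em Step 1: Reduction to a balanced cube.}
Let $\ell\leq v^{1/n}$, so that $Q$ can be covered with bounded overlap by subcubes of side length $\ell$.
If $F$ occupied less than half of each such subcube, the relative isoperimetric inequality would give $|F|\leq C(n)\ell L$.
This is false for a suitable $\ell=\ell(n,L)$.
The same argument applies to $Q\setminus F$.
By continuity, $F$ occupies exactly half of some subcube of side length $\ell$.
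After rescaling we may thus assume that $Q=Q'\times(0,1)$ with $Q'=(0,1)^{n-1}$, and that $u:={\bf 1}_F$ satisfies $\int_Qu=1/2$ and $|Du|(Q)\leq C$.\medskip

\noindent{\em Step 2: Good lines.}
We have $\int_Q\int_Q|u(x)-u(x')|\,dx\,dx'=1/2$.
Changing one coordinate at a time and then permuting the coordinates, we may assume that $m(y):=\int_0^1u(y,t)\,dt$ satisfies $\int_{Q'}2m(1-m)\,dy\geq1/(2n)$.
Hence
\begin{equation}\label{A1}
\min\{m(y),1-m(y)\}\geq\frac1{8n}
\end{equation}
on a subset of $Q'$ of measure at least $1/(2n)$.

By the slicing theorem \cite[Theorem 3.108]{AFP00}, for almost every $y$ the function $u(y,\cdot)$ coincides almost everywhere with a step function.
Its jump points $t$ satisfy $(y,t)\in\partial^*F$, and their number $k(y)$ satisfies $\int_{Q'}k\,dy\leq C$.
Let $\beta$ be the projection of $|Du|$ onto $Q'$ and let $\mathcal M\beta$ be its Hardy--Littlewood maximal function.
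For $0\leq t<t'\leq1$, the variation measure of the function $y\mapsto\int_t^{t'}u(y,\theta)\,d\theta$ is at most $\beta$.
The usual pointwise inequality for functions of bounded variation therefore gives
\begin{equation}\label{A2}
\Big|\int_t^{t'}\big(u(y,\theta)-u(y',\theta)\big)\,d\theta\Big|\leq C|y-y'|\big(\mathcal M\beta(y)+\mathcal M\beta(y')\big)
\end{equation}
for $y,y'$ outside a null set.
By first taking $t$ and $t'$ rational, we see that this null set can be chosen independently of $t$ and $t'$.
Consequently, there are an integer $k_0\leq C$ and a set $Y\subset Q'$ of measure at least $1/(4n)$ on which all these properties hold, together with $k\leq k_0$ and $\mathcal M\beta\leq k_0$.\medskip

\noindent{\em Step 3: Selection of a jump.}
Let $y\in Y$ and $J:=16n(k_0+1)$.
By \eqref{A1} there are $p,q\in J^{-1}\mathbb Z\cap(0,1)$ such that $u(y,\cdot)=0$ near $p$ and $u(y,\cdot)=1$ near $q$.
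Passing to a subset of $Y$ of outer measure at least $c$, we may assume that $p$ and $q$ do not depend on $y$.
We may also assume that $p<q$, since otherwise we replace $F$ by $Q\setminus F$.

For $s\in(0,1)$ consider the function
\[
[p,q]\ni t\mapsto\int_p^t(u(y,\theta)-s)\,d\theta.
\]
It is piecewise affine with nonzero slopes, decreasing near $p$, and increasing near $q$.
Its minimum is therefore attained at a jump point of $u(y,\cdot)$.
Among the $k_0+1$ values $s=j/(k_0+2)$, $1\leq j\leq k_0+1$, there are thus two, $s_1<s_2$, with a common minimizer $t(y)$.
Passing to a further subset of outer measure at least $c$, we may assume that $s_1$ and $s_2$ do not depend on $y$.

Let $y,y'\in Y$ with $t:=t(y)<t':=t(y')$.
By minimality,
\[
\int_t^{t'}(u(y,\theta)-s_2)\,d\theta\geq0\geq\int_t^{t'}(u(y',\theta)-s_1)\,d\theta.
\]
In view of \eqref{A2}, this implies $(s_2-s_1)(t'-t)\leq C|y-y'|$.
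Hence $y\mapsto t(y)$ extends to a $C$-Lipschitz function on $\R^{n-1}$.
Its graph $\Sigma$ is $C$-regular, and the projection of $\Sigma\cap\partial^*F\cap Q$ contains $Y$.
This proves the lemma.
\end{proof}

The proof of Lemma~\ref{L:top} follows the penalization method of David and Semmes \cite{DS00}, who used it to obtain results of the same kind.
We need their regularity theorem \cite[Theorem 2.11]{DS00} in the following form.

\begin{thm}[David--Semmes]\label{T:DS}
Let $U\subset\R^n$ be open, let $S$ be compact with $\cH^d(S)<\infty$, and let $k\geq1$.
Assume that
\begin{equation}\label{QM}
\cH^d(S\cap W)\leq k\,\cH^d(\phi(S\cap W)),\qquad W:=\{x\,:\,\phi(x)\neq x\},
\end{equation}
for all Lipschitz maps $\phi:\R^n\to\R^n$ such that $W\cup\phi(W)$ is relatively compact in $U$.
Let $S^*$ be the support of $\cH^d|_S$.
If $x\in S^*$ and $B(x,3R)\subset U$, then there is a compact $M$-regular set $\Sigma$, with $M=M(n,k)$, such that
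\[
S^*\cap B(x,R)\subset\Sigma\subset S^*\cap B(x,3R).
\]
\end{thm}

We also use the Federer--Fleming projection for the grid of closed cubes of side length $h$, cf.~\cite[Chapters 3 and 11]{DS00}.
Let $A$ be compact with $\cH^d(A)<\infty$ and let $A'\subset A$ be a Borel set.
Then there is a continuous map $p$ from $A$ into the $d$-skeleton of the grid which fixes the points of this skeleton, keeps each point in every cube containing it, and satisfies
\begin{equation}\label{FF}
\cH^d(p(A'))\leq C\cH^d(A').
\end{equation}
The map $p$ is a composition of radial projections in the faces of dimension larger than $d$.
Their centers are chosen outside the current image of $A$, and \eqref{FF} follows by averaging over the centers.

By a \emph{complex} we mean a finite union of closed faces of the grid of dimension at most $d$.
In each $d$-face that is not contained in $p(A)$ we project radially onto the boundary from a point outside $p(A)$.
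Composing with $p$, we get a continuous map $q$ from $A$ into a complex $\widetilde A$, with $|q(x)-x|\leq\sqrt n\,h$.
Here $\widetilde A$ consists of the $d$-faces contained in $p(A)$ and the $(d-1)$-faces that meet $q(A)$.

\begin{proof}[Proof of Lemma~\ref{L:top}]
Let $g$ be the map associated to $Y$ by \eqref{stable}, and let $\sqrt n\,h<a/2$.
We call a compact set $S$ \emph{spanning} if every continuous $\psi:S\to\R^d$ with $\psi=g$ on $S\cap\{|g|\geq a\}$ has a zero.
This property passes to compact supersets.
It also passes to images under continuous maps that fix the points of $S\cap\{|g|\geq a\}$.

If $S$ is spanning, then $g(S)$ contains every $w\in\R^d$ with $|w|<a$.
Otherwise we could compose $g$ with a homeomorphism of $\R^d$ that sends $w$ to $0$ and fixes all points of modulus at least $a$.
Since $g$ is $1$-Lipschitz, it follows that
\begin{equation}\label{A3}
\cH^d(S\cap\{|g|\leq a/4\})\geq c_1a^d,\qquad c_1=c_1(n)>0.
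\end{equation}

\noindent{\em Step 1: A spanning complex near $Y$.}
The construction above, with $A=A'=Y$, gives a map $q$ from $Y$ into a complex $S^0$.
This complex lies within distance $2\sqrt n\,h$ of $Y$, and $\cH^d(S^0)\leq CL$.
Suppose that $S^0$ is not spanning, and let $\psi$ be a corresponding map without zeros.
Replacing $\psi$ by $a\psi/|\psi|$ on $\{|g|\leq a\}$, we may assume that $|\psi-g|\leq2a$.
Then $|\psi\circ q-g|\leq3a$ on $Y$, which contradicts the stability of $Y$.
Thus $S^0$ is spanning.\medskip

\noindent{\em Step 2: A quasiminimal complex.}
For a positive integer $k_0$ we define
\[
\mathcal J(A):=\cH^d(A\cap S^0)+k_0\cH^d(A\setminus S^0).
\]
On complexes, $\mathcal J$ takes values that are nonnegative integer multiples of $h^d$.
It therefore has a minimizer $S$ among the spanning complexes.
As $\mathcal J(S)\leq CL$, we can fix $k_0=k_0(n,L,a)$ such that $\cH^d(S\setminus S^0)\leq c_1a^d/2$.
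Then \eqref{A3} yields
\begin{equation}\label{A4}
\cH^d(S\cap S^0\cap\{|g|\leq a/4\})\geq c_1a^d/2.
\end{equation}

We claim that $S$ satisfies \eqref{QM} in $U:=\{|g|<a/2\}$, with $k=Ck_0$.
Given $\phi$ and $W$, we apply the construction above to $A:=\phi(S)$ and $A':=\phi(S\cap W)$.
Every face of $S$ that meets $\{|g|\geq a\}$ is disjoint from $U$.
It is therefore fixed pointwise by $\phi$, by $p$, and by $q$.
Consequently, the complex $\widetilde A\supset q(\phi(S))$ is spanning.
Up to an $\cH^d$-null set, it is contained in $p(A)=(S\setminus W)\cup p(A')$.
By minimality and \eqref{FF},
\[
\mathcal J(S)\leq\mathcal J(\widetilde A)\leq\mathcal J(S)-\cH^d(S\cap W)+Ck_0\cH^d(\phi(S\cap W)),
\]
which proves the claim.

Let $R:=a/12$.
The set in \eqref{A4} lies in $B(0,3)$.
Up to a null set, it is covered by at most $Ca^{-n}$ balls $B(x,R)$ with $x\in S^*\cap B(0,3)$ and $|g(x)|\leq a/4$.
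For these balls $B(x,3R)\subset U$.
We apply Theorem~\ref{T:DS} to the ball that contains the largest part of this set.
This gives a compact $M_1$-regular set $\Sigma_h\subset B(0,4)$ with
\begin{equation}\label{A5}
\cH^d\big(\Sigma_h\cap\{\dist(\cdot,Y)\leq2\sqrt n\,h\}\big)\geq1/M_1,
\end{equation}
where $M_1=M_1(n,L,a)$ is independent of $h$.\medskip

\noindent{\em Step 3: The limit $h\to0$.}
By \eqref{regular} and \eqref{A5}, the diameters of the sets $\Sigma_h$ are bounded below.
Along a sequence $h\to0$, these sets converge in the Hausdorff metric to a compact set $\Sigma$, and the measures $\cH^d|_{\Sigma_h}$ converge weakly to a measure $m$.
This measure is Ahlfors regular with support $\Sigma$.
It is therefore comparable to $\cH^d|_\Sigma$, with constants depending only on $n$ and $M_1$.

If compact sets $A_h\subset\Sigma_h$ converge to $A$ along a subsequence, then $m(A)\geq\limsup\cH^d(A_h)$ along that subsequence.
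We apply this to the pieces of Lipschitz graphs in \eqref{regular}, using the Arzel\`a--Ascoli theorem for the graphs, and find that $\Sigma$ is $M$-regular for some $M=M(n,L,a)$.
Applying it to the sets in \eqref{A5} and increasing $M$ if necessary, we get $\cH^d(\Sigma\cap Y)\geq1/M$.
\end{proof}

\end{document}
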